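# Divergence of Random Walk Averages on Amenable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Averages along an aperiodic symmetric random walk on a group converge almost everywhere for every function in $L^p$, $p>1$, in every measure-preserving action. We study the endpoint $p=1$ and show that it fails on every finitely generated amenable group that is not virtually nilpotent. More generally, let $G$ be a countable amenable group with a nontrivial quotient in which all non-identity conjugacy classes are infinite. For a generic symmetric probability measure on $G$, the maximal operator of the convolution powers is not of weak type $(1,1)$. Moreover, every free action carries an integrable function whose averages are unbounded almost everywhere. The proof colours the group at random and places mass at rare points from which the walk reads off its own running time. It uses no structure theory, so it applies equally to solvable groups, groups of intermediate growth and simple groups.

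## 1 Introduction

Random walks provide a way to average over the orbits of any group action. They need no Følner sets, and spectral theory gives their convergence in $L^2$. Birkhoff's theorem, however, holds for all integrable functions, and it is natural to ask the same of random walks.

Let $G$ be a countable group with identity $e$, and let $\mu$ be a probability measure on $G$ with $\mu(g)=\mu(g^{-1})$. Given a probability-measure-preserving (p.m.p.) action on a standard space $X$, set
$$P_\mu f(x)=\sum_{g\in G}\mu(g)f(gx).$$
If $\mu(e)>0$, then $P_\mu^nf$ converges almost everywhere for $f\in L^p$, $p>1$ (Stein, 1961; Rota, 1962). The question is whether this remains true for $f\in L^1$. The same formula defines $P_\mu$ on $\ell^1(G)$, and we write $C(\mu)\in[0,\infty]$ for the best constant in
$$\lambda\,\big|\{x\in G:\sup_{n\ge0}P_\mu^nf(x)>\lambda\}\big|\le C(\mu)\,\|f\|_1,\qquad f\ge0,\ \lambda>0. \tag{1}$$

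A group is *ICC* if every element other than $e$ has an infinite conjugacy class. Our main result, Theorem 2, says that pointwise convergence and (1) both fail for a generic $\mu$ on every amenable group with a nontrivial ICC quotient. A finitely generated group has such a quotient exactly when it is not virtually nilpotent (Duguid and McLain, 1956; McLain, 1956; see Frisch et al., 2019). The result therefore covers the following families.

**Solvable groups.** All finitely generated solvable groups of exponential growth are included. Examples are lamplighter groups, the Baumslag–Solitar groups $BS(1,k)$ with $k\ge2$, and lattices in Sol.

**Groups of intermediate growth.** All of these are included, Grigorchuk's group among them.

**Simple and locally finite groups.** So are all infinite simple amenable groups, and the group of finitary permutations of $\mathbb N$.

### 1.1 Why the classical $L^1$ theory is insufficient

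Two kinds of averages do satisfy an $L^1$ theorem. The Cesàro means of $P_\mu^n$ are covered by Hopf's maximal inequality. Averages over tempered Følner sequences are covered by Lindenstrauss (2001).

Neither result controls a single power. A Cesàro mean barely notices mass that is concentrated near a point for a short time, whereas the supremum in (1) chooses the best time for each point. Suppose that mass is released in different regions at different times. What is released in one region can drift into others before their turn comes, and is then counted again. We arrange for this to happen on an unbounded number of time scales.

### 1.2 Invariant random fields and anchors

An *invariant field* is a random function $f:G\to[0,\infty)$ with values in a fixed finite set, such that $(f(xg))_{x\in G}$ has the same law for every $g\in G$. We construct our examples as invariant fields and transfer them to $\ell^1(G)$ and to free actions afterwards.

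Amenability enters through min-wise hashing (Broder, 1997). Take a finite nonempty $F\subset G$ and i.i.d. uniform variables $(U_z)_{z\in G}$. The *anchor* $\kappa(x)$ of $x$ is the point $z\in Fx$ with the smallest $U_z$. Then
$$\mathbb P\{\kappa(gx)\ne\kappa(x)\}=\frac{|Fg\,\triangle\,F|}{|Fg\cup F|},\qquad \kappa(x)=\kappa(x')\ \Longrightarrow\ x'x^{-1}\in F^{-1}F. \tag{2}$$
In an amenable group, the probability in (2) can be made arbitrarily small for all $g$ in a given finite set.

### 1.3 Related work

Ornstein (1968) constructed a self-adjoint Markov operator whose iterates diverge almost everywhere on an $L^1$ function. Tao (2015) adapted that construction to spherical averages on the free group. The idea of hiding mass in a tiny set and releasing it at staggered times comes from these two papers. There, the underlying space can be designed freely. Here the group is prescribed, and may satisfy laws or consist of torsion elements.

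For $G=\mathbb Z$, inequality (1) is known under monotonicity, moment or regularity assumptions on $\mu$ (Bellow, Jones and Rosenblatt, 1994; Bellow and Calderón, 1999; Wedrychowicz, 2010; Cuny, 2016). For finitely supported measures on groups of polynomial growth, it follows from the Gaussian bounds of Hebisch and Saloff-Coste (1993). Convolution powers on general groups are studied by Jones, Rosenblatt and Tempelman (1994) and surveyed by Nevo (2006). We know of no published failure of the $L^1$ theorem for a symmetric measure on an amenable group.

Our group-theoretic input is closest to Frisch et al. (2019), who build non-Liouville walks on ICC groups from "super-switching" elements and record times; see also Erschler and Kaimanovich (2023). Lemma 2 is a version of their super-switching lemma for many elements at once. Lemma 3(iii) is a second-moment argument in the spirit of the soft covering lemma of Wyner (1975).

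## 2 Methodology

### 2.1 Colours that record time

We begin with a model that involves no group. Fix an integer $M\ge8$ and put
$$\beta=M^{-2},\qquad T=7M^2,\qquad L=200T^3,\qquad \rho=\frac{1-\beta}{L},\qquad \delta_0=\frac{\exp(-9)}{40}.$$
The elements of $\{1,\dots,L\}$ are called *types*. For a finite word $\alpha$ of types, let $\tau_j(\alpha)$ be the last position carrying a type at least $j$, or $0$ if there is none. Define
$$c_j(\alpha)=\tau_j(\alpha)-\tau_{j+1}(\alpha),\qquad j=1,\dots,L.$$
These *colours* add up to the length $|\alpha|$. Let $\pi_j$ be the law of $c_j(\alpha)$ when $\alpha$ is drawn with probability $\beta\rho^{|\alpha|}$. Note that $\pi_j(d)>0$ for every integer $d\ge0$.

A word is *simple* if its length is at most $T$ and no type occurs twice. Write $\max\gamma$ for the largest type in a word $\gamma$, with $\max\gamma=0$ for the empty word. For $c\in\mathbb Z_{\ge0}^L$, put $|c|=\sum_jc_j$ and
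$$\phi_{\alpha,\gamma}(c)=\prod_{j>\max\gamma}\frac{\mathbf 1\{c_j=c_j(\alpha)\}}{\pi_j(c_j(\alpha))},\qquad
Z(c,N)=\beta\rho^{N-1}\sum_{\substack{\alpha,\gamma\text{ simple}\\ |\alpha|+|\gamma|=N-1}}\phi_{\alpha,\gamma}(c). \tag{3}$$

To interpret (3), think of a particle that follows $\alpha$ and is then released with colours $c_j(\alpha)$. It next follows $\gamma$, and each step of type $\ell$ resamples the colours with index at most $\ell$. Then $Z(\cdot,N)$ is the resulting density after $N$ steps.

**Lemma 1.** *(i) Under the law $\beta\rho^{|\alpha|}$, the colours $c_1(\alpha),\dots,c_L(\alpha)$ are independent, and $\mathbb P\{c_1+\dots+c_\ell=d\}=(1-\ell\rho)(\ell\rho)^d$.*

*(ii) Let $c\sim\pi_1\otimes\dots\otimes\pi_L$. With probability at least $0.08$, we have $|c|\le6M^2$ and*
$$Z(c,N)\ge2\delta_0\log(M/8)-1\quad\text{whenever }0\le N-1-|c|\le8M.$$

### 2.2 Choosing the step distribution

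In Sections 2.2 and 2.3, $G$ is a nontrivial countable amenable ICC group. In particular it is infinite. The steps of each type come from the following lemma.

**Lemma 2.** *Let $B,\Gamma\subset G$ be finite sets containing $e$, and let $n\ge1$. There is a symmetric set $\Sigma$ of $2n$ elements such that, for all $\sigma,\sigma'\in\Sigma$, $q\in B$, $k\in B\setminus\{e\}$ and $\iota\in\{1,-1\}$:*

*(a) $\sigma\notin\Gamma$, and $\sigma'q\sigma^{-1}\notin\Gamma$ unless $\sigma'=\sigma$ and $q=e$;*

*(b) if $\sigma'\ne\sigma^{\pm1}$, then $(\sigma'q\sigma^{-1})\,k\,(\sigma'q\sigma^{-1})^{-1}\notin\Gamma$;*

*(c) if $\sigma'\ne\sigma^{\pm1}$ and $(\iota,q)\ne(1,e)$, then $(\sigma^\iota q\sigma^{-1})(\sigma'^{\,\iota}q\sigma'^{-1})^{-1}\notin\Gamma$.*

Algorithm 1 perturbs a given measure. The order of its choices matters: all the sizes $n_m$ are fixed before any new group element is selected.

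> **Algorithm 1.** Perturbing a step distribution.
>
> **Input:** a finitely supported symmetric probability $\mu_0$, a weight $\theta\in(0,1)$, an integer $M\ge8$.
>
> 1. Put $R=\lceil T/\theta\rceil$ and $Q=\max_{j\le L,\,d\le T}1/\pi_j(d)$. Let $A\ni e$ be the set of products of at most $R$ elements of $\operatorname{supp}\mu_0$.
> 2. For $m=1,\dots,L+1$ in turn, put
> $$K_m=\Big(|A|+2\sum_{i<m}n_i\Big)^{10T+10},\quad J_m=3L(L+1)K_m^3,\quad n_m=\big\lceil2(L+1)(100R)^2J_m^2\,Q^{J_m}\big\rceil.$$
> 3. Choose a finite symmetric $H\subset G$ with $|H|\ge n_{L+1}$. Put $\varepsilon=(200L|H|K_{L+1}^2)^{-1}$ and $D_0=\{e\}$.
> 4. For $\ell=1,\dots,L$ in turn:
>    - let $B_\ell$ be the set of products of at most $10T+10$ elements of $A\cup H\cup\Sigma_1\cup\dots\cup\Sigma_{\ell-1}$;
>    - choose a finite nonempty $F_\ell$ with $|F_\ell g\triangle F_\ell|\le\varepsilon|F_\ell|$ for all $g\in B_\ell$, and put $D_\ell=D_{\ell-1}\cup F_\ell^{-1}F_\ell$;
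>    - choose $\Sigma_\ell$ by Lemma 2 with $B=B_\ell$, $\Gamma=B_\ell D_\ell B_\ell$ and $n=n_\ell$.
>
> **Output:** $\displaystyle\mu=(1-\theta)\mu_0+\theta\Big(\beta\,\mathrm{Unif}(H)+\rho\sum_{\ell=1}^L\mathrm{Unif}(\Sigma_\ell)\Big)$.

The elements of $\Sigma_\ell$ are the *letters of type $\ell$*. Define $B_\ell^\circ\subset B_\ell$ in the same way as $B_\ell$ but without $H$, so that $|B_\ell^\circ|\le K_\ell$.

**Definition.** An *itinerary* is a sequence $w=(a_0,\sigma_1,a_1,\dots,\sigma_k,a_k)$, where $a_i\in A$ and the $\sigma_i$ are letters whose types form a simple word $\alpha$. Its product is $[w]=a_k\sigma_k\cdots\sigma_1a_0$, and we write $c_j(w)=c_j(\alpha)$. For $1\le j\le L$, its *$j$-stem* is the itinerary $(a_0,\sigma_1,\dots,a_{\tau-1},\sigma_\tau,e)$ with $\tau=\tau_j(\alpha)$, read as $(e)$ if $\tau=0$. The set of all $j$-stems is $\mathcal S_j$.

There are at most $K_{L+1}$ itineraries. An itinerary and its $j$-stem have the same colour $c_j$.

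For each $j\le L$, let $\kappa_j$ be the anchor map built from $F_j$. Attach to each *cell* $(j,z)$, $z\in G$, a colour with law $\pi_j$. All uniform variables and all colours are independent. Let $\xi_j(x)$ be the colour of the cell $(j,\kappa_j(x))$, and put $\xi=(\xi_1,\dots,\xi_L)$. Our invariant field is
$$f(y)=\prod_{j=1}^L\ \prod_{w\in\mathcal S_j}\frac{\mathbf 1\{\xi_j([w]y)=c_j(w)\}}{\pi_j(c_j(w))}. \tag{4}$$
It takes two values, and is nonzero only at points from which every stem leads to its own colour.

### 2.3 A finite-horizon lower bound

**Theorem 1.** *The output $\mu$ of Algorithm 1 and the field (4) satisfy $\mathbb Ef(e)=1$ and*
$$\mathbb P\Big\{\max_{1\le n\le R}P_\mu^nf(e)\ge\delta_0\log(M/8)-2\Big\}\ge\frac1{20}.$$

The proof uses paths made of an itinerary $v$, one step $h\in H$, and a second itinerary $b$. The *shape* $\mathsf s$ of such a path records the elements of $A$ in $v$ and $b$, together with their type words $\alpha$ and $\gamma$. Define
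$$Y_{\mathsf s}=\text{the average of }f\big([v]^{-1}h^{-1}[b]^{-1}\big)\text{ over all paths }(v,h,b)\text{ of shape }\mathsf s.$$
The next lemma shows that these averages reproduce the model of Section 2.1.

**Lemma 3.** *(i) If $w\ne w'$ belong to $\mathcal S_j$, then $[w'][w]^{-1}\notin D_j$.*

*(ii) Let $v$ be an itinerary, $w\in\mathcal S_j$ and $u=[w][v]^{-1}$. At least one of the following holds.*

- *Central case: $w$ is the $j$-stem of $v$.*
- *Free case: $u\,h^{-1}h'\,u^{-1}\notin D_j$ for all distinct $h,h'\in H$.*
- *Linked case: $u=p\,\sigma^\iota q\,\sigma^{-1}r$, where $\sigma$ is a letter of $v$ of some type $\ell\ge j$, the elements $p,q,r$ lie in $B_\ell^\circ$, $\iota=\pm1$, and $(\iota,q)\ne(1,e)$.*

*(iii) There is an event $\mathcal G$ of probability at least $0.99$ such that, for every shape $\mathsf s$ with type words $\alpha,\gamma$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\,\big|Y_{\mathsf s}-\phi_{\alpha,\gamma}(\xi(e))\big|\Big]\le\frac1{100R}.$$

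Part (i) makes the constraints in (4) independent. Part (ii) identifies the step that averages out each constraint. Free constraints are very numerous, and the step $h$ has enough values to average them out. Linked constraints need not respond to $h$, because $u$ may commute with $H$. They are averaged out by the letter $\sigma$, since their number depends only on the sizes of lower types. The proofs are in Appendix A.

### 2.4 Extension to generic measures and free actions

Let $\mathcal M(G)$ be the complete metric space of symmetric probability measures on $G$, with the $\ell^1$ distance.

**Theorem 2.** *Let $G$ be a countable amenable group with a nontrivial ICC quotient, for instance any finitely generated amenable group that is not virtually nilpotent. There is a dense $G_\delta$ subset of $\mathcal M(G)$ whose elements $\mu$ have full support and satisfy the following.*

*(i) $C(\mu)=\infty$.*

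*(ii) In every free p.m.p. action of $G$, there is a nonnegative $f\in L^1$ with $\limsup_nP_\mu^nf=\infty$ almost everywhere.*

The same measure works for all free actions.

### 2.5 The role of amenability

Amenability cannot be removed from part (i). This follows from the filling scheme of Chacon and Ornstein (1960), used in the way Ouyang, Spector and Stockdale (2026) use an obstacle problem.

**Proposition 1.** *If $P_\mu$ has norm $\varrho<1$ on $\ell^2(G)$, then $C(\mu)\le1+(1-\varrho)^{-2}$.*

By Kesten (1959), $\varrho<1$ whenever the support of a symmetric $\mu$ generates a nonamenable group. Combining this with Theorem 2 gives a characterization.

**Corollary 1.** *A finitely generated group that is not virtually nilpotent is amenable if and only if it carries a symmetric probability measure $\mu$ with generating support and $C(\mu)=\infty$.*

## 3 Discussion

We have shown that a finitely generated amenable group must be virtually nilpotent if all of its aperiodic symmetric walks obey the $L^1$ ergodic theorem. Our argument says nothing about virtually nilpotent groups. In particular, it does not settle the classical case of an arbitrary symmetric measure on $\mathbb Z$. It needs a step $h$ that preserves the colours of a point while changing the colours of its neighbours, which cannot happen when steps commute.

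The measures in Theorem 2 have infinite support, and we obtain no bound on their moments or entropy. It would be interesting to classify the groups on which failure occurs for a finitely supported measure.

## A Technical proofs

### A.1 Proof of Lemma 1

(i) Cutting $\alpha$ at the positions $\tau_j(\alpha)$ writes it uniquely as a concatenation $\alpha_L\cdots\alpha_1$. Here $\alpha_j$ is either empty or a word over $\{1,\dots,j\}$ ending in $j$, and $|\alpha_j|=c_j(\alpha)$. Every such sequence of blocks occurs. The weight $\rho^{|\alpha|}$ is multiplicative, so the blocks are independent. The suffix $\alpha_\ell\cdots\alpha_1$ ranges over all words on $\ell$ types, with probability proportional to $\rho^{\text{length}}$. This gives the geometric law.

(ii) Let $\tilde Z$ be the expression (3) with the sum taken over all words, simple or not. Put
$$u_\ell=1-\ell\rho=\beta+(L-\ell)\rho,\qquad t_\ell=c_1+\dots+c_\ell.$$
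Suppose $0\le N-1-|c|\le8M$, fix $\ell\ge1$, and put $d=t_\ell+N-1-|c|$.

The words $\gamma$ of length $s\ge1$ with $\max\gamma=\ell$ have total weight
$$\sum\rho^{s}=(\ell\rho)^s-(\ell\rho-\rho)^s\ge s\rho(\ell\rho-\rho)^{s-1}.$$
For such a $\gamma$ with $s\le d$, the sum $\sum_{|\alpha|=N-1-s}\beta\rho^{|\alpha|}\phi_{\alpha,\gamma}(c)$ is the probability that $|\alpha|=N-1-s$, given $c_j(\alpha)=c_j$ for all $j>\ell$. By (i), it equals $u_\ell(\ell\rho)^{d-s}$. Summing over $1\le s\le d$, the words with $\max\gamma=\ell$ contribute at least
$$\tfrac12\,\rho\,u_\ell\,d^2\,(\ell\rho-\rho)^d \tag{5}$$
to $\tilde Z(c,N)$.

Let $\mathcal L=\{\ell:u_\ell\le1/(8M)\}$, and let $E_\ell$ be the event $1\le u_\ell t_\ell\le2$. For $\ell\in\mathcal L$, on $E_\ell$ we have $1\le u_\ell d\le3$. Since $\rho\le\beta\le u_\ell\le1/64$, we also have $\ell\rho-\rho\ge1-2u_\ell\ge\exp(-3u_\ell)$. Hence (5) is at least $20\delta_0\,\rho/u_\ell$. For all the stated $N$ at once,
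$$\tilde Z(c,N)\ge20\delta_0\,W,\qquad W=\sum_{\ell\in\mathcal L}\frac{\rho}{u_\ell}\mathbf 1_{E_\ell}.$$

Comparison with an integral gives
$$\Lambda:=\sum_{\ell\in\mathcal L}\frac\rho{u_\ell}\ge\int_\beta^{1/(8M)}\frac{du}u=\log(M/8).$$
For $\ell\in\mathcal L$, part (i) gives
$$\mathbb P(E_\ell)\ge(1-u_\ell)^{1+1/u_\ell}-(1-u_\ell)^{2/u_\ell}\ge0.35-\exp(-2)\ge\tfrac15.$$
Thus $0\le W\le\Lambda$ and $\mathbb EW\ge\Lambda/5$, which forces $\mathbb P\{W\ge\Lambda/10\}\ge0.1$.

A uniformly random word of length at most $T$ repeats a type with probability at most $T^2/(2L)$. Also $\mathbb E\phi_{\alpha,\gamma}(c)=1$. Therefore
$$\mathbb E\sum_{N\le T+1}\big(\tilde Z(c,N)-Z(c,N)\big)\le(T+1)\frac{T^2}{L}\le0.01,$$
so this sum exceeds $1$ with probability at most $0.01$. Finally, $\mathbb P\{|c|>6M^2\}\le\exp(-6)$, and $|c|\le6M^2$ implies $N\le T+1$ for the stated $N$. The claim follows because $0.1-0.01-\exp(-6)>0.08$. ∎

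### A.2 Proof of Lemma 2

By amenability, there are finitely supported symmetric probabilities $\eta_i$ with $\|t\eta_i-\eta_i\|_1\to0$ for each $t\in G$. For example, convolve the uniform law on a left Følner set with its reflection. We claim that, as $i\to\infty$,
$$\sup_{q\in G}\ \eta_i\{\sigma:\sigma q\sigma^{-1}=g\}\to0\quad\text{for each }g\ne e, \tag{6}$$
$$\sup_{g\in G}\ \eta_i\{\sigma:\sigma q\sigma^{-1}=g\}\to0\quad\text{for each }q\ne e, \tag{7}$$
$$\sup_{q,g\in G}\ \eta_i\{\sigma:\sigma q\sigma=g\}\to0. \tag{8}$$

For (6), call the set $E$. Since $G$ is ICC, we can choose $t_1,\dots,t_m$ for which the conjugates $t_agt_a^{-1}$ are distinct. Whatever $q$ is, the sets $t_aE$ are then disjoint. So $\eta_i(E)\le1/m+o(1)$ uniformly in $q$, and $m$ is arbitrary. Replacing $\sigma$ by $\sigma^{-1}$ gives (7).

For (8), again call the set $E$, and let $t\ne e$. If $\sigma$ and $t\sigma$ both lie in $E$, then $\sigma(qtq^{-1})\sigma^{-1}=t^{-1}$. By (6), $\eta_i(E\cap t^{-1}E)\to0$ uniformly in $q$ and $g$. For any distinct $t_1,\dots,t_m$, the sets $t_aE$ therefore have measure $\eta_i(E)+o(1)$, and their pairwise intersections have measure $o(1)$. Bonferroni's inequality gives $\eta_i(E)\le1/m+o(1)$, which proves (8). Taking $q=e$ in (8) shows that the largest atom of $\eta_i$ tends to zero.

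Draw $s_1,\dots,s_n$ independently from $\eta_i$, and let $\sigma,\sigma'$ range over the $2n$ symbols $s_a^{\pm1}$. Statements (a)–(c) impose finitely many conditions. Each fails with probability tending to zero, for the following reasons.

- The condition $\sigma\notin\Gamma$ follows from the bound on atoms. So does the second part of (a) when $\sigma$ and $\sigma'$ come from different draws.
- In (a), the case $\sigma'=\sigma$, $q\ne e$ follows from (7). The case $\sigma'=\sigma^{-1}$ follows from (8).
- In (b), condition on $\sigma$. The element in question is a conjugate of $k$, so it is not $e$. Apply (6) to $\sigma'$ for each $g\in\Gamma\setminus\{e\}$.
- In (c), condition on $\sigma'$. Apply (7) if $\iota=1$, and (8) if $\iota=-1$.

Hence some outcome satisfies all the conditions. By (a) with $q=e$, its $2n$ symbols are distinct group elements. ∎

### A.3 Proof of Lemma 3

The product of an itinerary has at most $2T+1$ factors. Every product of lower-type letters and elements of $A\cup H$ used below has at most $10T+10$ factors, so it lies in the relevant $B_\ell$. The sets $B_\ell$ are symmetric, and $D_j\subset D_\ell$ for $j\le\ell$.

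**Proof of (i).** Call an itinerary its own $0$-stem. We show, for all $0\le j\le L$ and all itineraries $w,w'$, that
$$[w'][w]^{-1}\in D_j\quad\Longrightarrow\quad w\text{ and }w'\text{ have the same }j\text{-stem}. \tag{9}$$
We induct on the total number of letters. If neither itinerary has a letter of type at least $j$, the claim is immediate. Otherwise, let $\ell\ge j$ be the largest type present.

If type $\ell$ occurred in only one itinerary, then $[w'][w]^{-1}$ would equal $p\sigma r$ with $\sigma\in\Sigma_\ell$ and $p,r\in B_\ell$. This contradicts Lemma 2(a). So $w=(w_1,\sigma,w_2)$ and $w'=(w_1',\sigma',w_2')$, where $\sigma,\sigma'\in\Sigma_\ell$ and the four pieces are itineraries with lower types. Then
$$[w'][w]^{-1}=[w_2']\,\sigma'\,[w_1'][w_1]^{-1}\,\sigma^{-1}\,[w_2]^{-1}.$$
Lemma 2(a) forces $\sigma'=\sigma$ and $[w_1']=[w_1]$. The induction hypothesis with $j=0$ gives $w_1'=w_1$. What remains is $[w_2'][w_2]^{-1}\in D_j$, so $w_2$ and $w_2'$ have the same $j$-stem. This proves (9), and hence (i).

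**Proof of (ii).** Delete from $v$ and $w$ their longest common initial segment that ends in a letter; it may be empty. Call the remaining itineraries $v'$ and $w'$, so that $u=[w'][v']^{-1}$.

Suppose neither $v'$ nor $w'$ has a letter of type at least $j$. As $w$ is a $j$-stem, $w'$ then has no letters at all, and $w$ is the $j$-stem of $v$. This is the central case.

Otherwise, let $\ell\ge j$ be the largest type in $v'$ and $w'$. Write $k=h^{-1}h'\ne e$. There are three possibilities.

- Type $\ell$ occurs once. Then $u=p\sigma r$ with $\sigma\in\Sigma_\ell$, and $uku^{-1}=p\,\sigma(rkr^{-1})\sigma^{-1}p^{-1}$ with $rkr^{-1}\in B_\ell\setminus\{e\}$. Lemma 2(a) gives the free case.
- Type $\ell$ occurs as $\sigma$ in $v'$ and as $\sigma'\ne\sigma^{\pm1}$ in $w'$. Then $u=p\sigma'q\sigma^{-1}r$ with $p,q,r\in B_\ell^\circ$. Lemma 2(b), applied to $rkr^{-1}$, gives the free case.
- Type $\ell$ occurs as $\sigma$ in $v'$ and as $\sigma^\iota$ in $w'$. Then $u=p\sigma^\iota q\sigma^{-1}r$ with $p,q,r\in B_\ell^\circ$. If $(\iota,q)=(1,e)$, then (9) with $j=0$ shows that $v'$ and $w'$ agree up to and including $\sigma$. That contradicts the maximality of the deleted segment, so we are in the linked case.

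**Proof of (iii).** For a path $\omega=(v,h,b)$, write $y_\omega=[v]^{-1}h^{-1}[b]^{-1}$. Let $\mathcal G$ be the event that, for every path $\omega$ and every $j$,
$$\kappa_j([w]y_\omega)=\kappa_j([b]^{-1})\quad\text{for the }j\text{-stem }w\text{ of }v, \tag{10}$$
$$\kappa_j([b]^{-1})=\kappa_j(e)\quad\text{if all types in }b\text{ are below }j. \tag{11}$$
In (10) we have $[w][v]^{-1}h^{-1}\in B_j$, and in (11) we have $[b]^{-1}\in B_j$. By (2), each equality fails with probability at most $\varepsilon$. There are at most $2L|H|K_{L+1}^2$ equalities, so $\mathbb P(\mathcal G)\ge0.99$.

The event $\mathcal G$ depends only on the anchors. From now on we condition on anchors for which it holds, and we fix a shape with type words $\alpha,\gamma$.

*Step 1: reduction to overlaps.* By (i) and (2), the factors of $f(y_\omega)$ refer to distinct cells. By (10) and (11), the central factors with $j>\max\gamma$ multiply to $\phi:=\phi_{\alpha,\gamma}(\xi(e))$, for every $\omega$ of this shape. Write $f(y_\omega)=\phi V_\omega$, and let $I_\omega$ be the set of cells used by $V_\omega$.

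The family $(V_\omega)$ is independent of $\phi$, and $\mathbb E\phi=\mathbb EV_\omega=1$. Factorizing over cells gives
$$\mathbb E[V_\omega V_{\tilde\omega}]\le Q^{|I_\omega\cap I_{\tilde\omega}|}.$$
By the Cauchy–Schwarz inequality,
$$\big(\mathbb E|Y_{\mathsf s}-\phi|\big)^2\le\mathbf E\,Q^{|I_\omega\cap I_{\tilde\omega}|}-1. \tag{12}$$
Here $\mathbf E$ refers to two independent uniform paths $\omega,\tilde\omega$ of the given shape. Within each path, the letters and $h$ are independent and uniform.

*Step 2: a list of candidate cells.* To each $\omega$ we attach a list of cells. Each entry has a *rank* and a *controlling coordinate*.

1. Let $\sigma$ be a letter of $v$ of type $m$. For all $j\le m$, all $p,q,r\in B_m^\circ$ and all $\iota=\pm1$ with $(\iota,q)\ne(1,e)$, list $(j,\kappa_j(p\sigma^\iota q\sigma^{-1}r\,h^{-1}[b]^{-1}))$. These entries have rank $m$ and are controlled by $\sigma$.
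2. For $j\le m=\max\gamma$, list $(j,\kappa_j([b]^{-1}))$. These entries have rank $m$ and are controlled by the letter of type $m$ in $b$.
3. For each $j$ and each $w\in\mathcal S_j$ in the free case relative to $v$, list $(j,\kappa_j([w]y_\omega))$. These entries have rank $L+1$ and are controlled by $h$. The set of such pairs $(j,w)$ does not depend on $h$.

By (ii) and (10), the list contains $I_\omega$. For each $m\le L+1$, it has at most $J_m$ entries of rank at most $m$.

Fix an entry of rank $m$, and hold fixed all coordinates of $\omega$ except the controlling one. We claim that the entry equals any prescribed cell with probability at most $1/n_m$. Suppose two values of the controlling coordinate give the same cell, and apply (2).

- In case 1, we obtain $(\sigma^\iota q\sigma^{-1})(\sigma'^{\,\iota}q\sigma'^{-1})^{-1}\in p^{-1}D_jp$. Lemma 2(c) gives $\sigma'=\sigma^{\pm1}$, so at most two of the $2n_m$ values qualify.
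- In case 2, $[b]^{-1}=p\sigma^{-1}r$ with $p,r\in B_m$, and we obtain $\sigma^{-1}\sigma'\in p^{-1}D_jp$. Lemma 2(a) gives $\sigma'=\sigma$.
- In case 3, the definition of the free case gives $h=h'$, and $|H|\ge n_{L+1}$.

This proves the claim.

*Step 3: summing over ranks.* Suppose $I_\omega\cap I_{\tilde\omega}$ is nonempty. Let $m$ be the smallest number such that each of its cells appears with rank at most $m$ in both lists. Then $|I_\omega\cap I_{\tilde\omega}|\le J_m$.

By minimality, some entry of rank exactly $m$ in one list equals an entry of rank at most $m$ in the other. By Step 2 and a union bound, this has probability at most $2J_m^2/n_m$. The right side of (12) is therefore at most
$$\sum_{m=1}^{L+1}\frac{2J_m^2\,Q^{J_m}}{n_m}\le\frac1{(100R)^2},$$
by the choice of $n_m$. Averaging over the anchors completes the proof. ∎

### A.4 Proof of Theorem 1

Given the anchors, the factors in (4) refer to distinct cells, by Lemma 3(i) and (2). They are independent and have mean one, so $\mathbb Ef(e)=1$.

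By symmetry of $\mu$, the quantity $P_\mu^nf(e)$ is the mean of $f((g_n\cdots g_1)^{-1})$ over independent steps $g_i\sim\mu$. Label each step by the component of $\mu$ from which it was drawn. The number $N_n$ of steps not drawn from $\mu_0$ is $\mathrm{Binomial}(n,\theta)$.

For $n\le R$, keep only those sequences with exactly one $H$-step, and with simple type words $\alpha$ before it and $\gamma$ after it. Each run of $\mu_0$-steps multiplies to an element of $A$. Thus $g_n\cdots g_1=[b]\,h\,[v]$ for a path $(v,h,b)$, and this path is uniform given its shape. Let $p_n(\mathsf s)$ be the probability of obtaining the shape $\mathsf s$. Then
$$P_\mu^nf(e)\ge\sum_{\mathsf s}p_n(\mathsf s)\,Y_{\mathsf s}.$$
Given $N_n=N$, each pair $(\alpha,\gamma)$ with $|\alpha|+|\gamma|=N-1$ has probability $\beta\rho^{N-1}$. Writing $c=\xi(e)$, we obtain
$$P_\mu^nf(e)\ge\sum_{N\ge1}\mathbb P\{N_n=N\}\,Z(c,N)-\mathcal E, \tag{13}$$
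where
$$\mathcal E=\sum_{n=1}^R\sum_{\mathsf s}p_n(\mathsf s)\,\big|Y_{\mathsf s}-\phi_{\alpha,\gamma}(c)\big|.$$
Lemma 3(iii) gives $\mathbb E[\mathbf 1_{\mathcal G}\mathcal E]\le0.01$, so $\mathbb P\{\mathcal E>1\}\le0.02$. Since $c\sim\bigotimes_j\pi_j$, with probability at least $0.06$ we have both $\mathcal E\le1$ and the conclusion of Lemma 1(ii).

On this event, choose $n=\lceil(|c|+4M)/\theta\rceil\le R$. Then $N_n$ has mean in $[|c|+4M,\,|c|+4M+1]$ and variance at most $7M^2$. By Chebyshev's inequality, $0\le N_n-1-|c|\le8M$ with probability at least $1-7/16>1/2$. Since $Z\ge0$, (13) yields
$$P_\mu^nf(e)\ge\tfrac12\big(2\delta_0\log(M/8)-1\big)-1\ge\delta_0\log(M/8)-2.\qquad∎$$

### A.5 Proof of Theorem 2

For $k\ge1$, let $\mathcal U_k$ be the set of $\mu\in\mathcal M(G)$ for which some invariant field $f$ and some integer $R$ satisfy
$$\mathbb Ef(e)<2^{-k},\qquad\mathbb P\Big\{\max_{n\le R}P_\mu^nf(e)>k\Big\}>1-2^{-k}. \tag{14}$$

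**Openness.** Invariant fields are bounded, and
$$|P_\mu^nf-P_{\mu'}^nf|\le n\,\|\mu-\mu'\|_1\,\|f\|_\infty.$$
The strict inequalities in (14) therefore persist near $\mu$, so $\mathcal U_k$ is open.

**Density.** First let $G$ itself be ICC. Take any finitely supported $\mu_0\in\mathcal M(G)$ and any $\theta\in(0,1)$. Choose $m$ with $(19/20)^m<2^{-k}$, and then $M$ with $\delta_0\log(M/8)-2>2^{k+1}mk$.

Let $\mu$ be the output of Algorithm 1, and let $f_1,\dots,f_m$ be independent copies of (4). By Theorem 1, the field $2^{-k-1}m^{-1}\sum_if_i$ satisfies (14). Since $\|\mu-\mu_0\|_1\le2\theta$, the set $\mathcal U_k$ is dense.

In general, let $\bar G$ be a nontrivial ICC quotient of $G$; it is amenable. Run the construction on $\bar G$ with the image $\bar\mu_0$ of $\mu_0$, obtaining a measure $(1-\theta)\bar\mu_0+\theta\bar\nu$. Lift $\bar\nu$ to $G$ along a section and symmetrize, which leaves its image unchanged. Call the result $\nu$. The pulled-back field satisfies (14) for $(1-\theta)\mu_0+\theta\nu$, which proves density.

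The sets $\{\mu:\mu(g)>0\}$ are also open and dense. By Baire's theorem, the measures of full support in $\bigcap_k\mathcal U_k$ form a dense $G_\delta$ set. Fix such a $\mu$, fix $k$, and take $f$ and $R$ as in (14). By monotone convergence, there is a finite set $\Omega\ni e$ with
$$\mathbb P\Big\{\max_{n\le R}\sum_{g\in\Omega}\mu^{*n}(g)f(g)>k\Big\}>1-2^{-k}. \tag{15}$$

**Proof of (i).** We use the transference argument of Calderón (1968). Choose a finite nonempty $F$ with $|\Omega F|\le2|F|$. Apply (1) to $f\mathbf 1_{\Omega F}$ with $\lambda=k$, and take expectations. By (15) and invariance,
$$k\,(1-2^{-k})\,|F|\le C(\mu)\cdot2|F|\cdot2^{-k}.$$
As $k$ is arbitrary, $C(\mu)=\infty$.

**Proof of (ii).** We use the theorem of Abért and Weiss (2013) that Bernoulli actions are weakly contained in every free p.m.p. action, in the following form. Let $f'$ be a finite-valued field that is an equivariant measurable function of i.i.d. labels on $G$, and let $\Omega$ be finite. Then every free action carries a function $\psi$, with values in the same finite set, such that the law of $(\psi(gx))_{g\in\Omega}$ is arbitrarily close to that of $(f'(g))_{g\in\Omega}$.

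To put our field in this form, attach an independent copy $f^{(z)}$ of $f$ to each $z\in G$. Take independent anchors $\kappa$ as in Section 1.2, and set
$$f'(x)=f^{(\kappa(x))}\big(x\,\kappa(x)^{-1}\big).$$
This is an equivariant function of i.i.d. labels. Given that $\kappa$ is constant on $\Omega$, the restriction $f'|_\Omega$ has the law of $f|_\Omega$, by invariance. By (2), the probability of that event can be made arbitrarily close to one.

The strict inequalities $\mathbb Ef(e)<2^{-k}$ and (15) involve only the law of $f|_\Omega$ on a finite set. Consequently, every free action carries a function $\psi_k\ge0$ with $\int\psi_k<2^{-k}$, such that $\sup_nP_\mu^n\psi_k>k$ outside a set of measure less than $2^{-k}$.

The sum $\psi=\sum_k\psi_k$ is integrable. By the Borel–Cantelli lemma, $\sup_nP_\mu^n\psi=\infty$ almost everywhere. Each $P_\mu^n\psi$ is finite almost everywhere, so $\limsup_nP_\mu^n\psi=\infty$ almost everywhere. ∎

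### A.6 Proof of Proposition 1

Fix $0\le f\in\ell^1(G)$ and $\lambda>0$. Put $g_0=f$, and for $n\ge0$ define
$$\nu_n=\min\Big\{g_n,\ \lambda-\sum_{i<n}\nu_i\Big\},\qquad g_{n+1}=P_\mu(g_n-\nu_n),\qquad\nu=\sum_{n\ge0}\nu_n.$$
Then $0\le\nu\le\lambda$ and $\|\nu\|_1\le\|f\|_1$. By induction,
$$P_\mu^nf=(g_n-\nu_n)+\sum_{i\le n}P_\mu^{\,n-i}\nu_i.$$

The set $\{\nu=\lambda\}$ has at most $\|f\|_1/\lambda$ points. Outside it, $g_n=\nu_n$ for all $n$, and so
$$\sup_nP_\mu^nf\le S:=\sum_{j\ge0}P_\mu^j\nu.$$
Finally,
$$\|S\|_2^2\le(1-\varrho)^{-2}\|\nu\|_2^2\le(1-\varrho)^{-2}\lambda\|f\|_1.$$
Chebyshev's inequality bounds $|\{S>\lambda\}|$ by $(1-\varrho)^{-2}\|f\|_1/\lambda$. Adding the two bounds proves the proposition. ∎
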